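# The Oracle Complexity of Goldstein Stationarity from Low to High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many exact gradient queries and how many exact value queries a randomized algorithm needs to find a Goldstein stationary point of a Lipschitz function. The result holds in every dimension above a polylogarithmic threshold, and it improves both the known algorithms and the known lower bounds. The lower bounds build on Shamir's hidden-channel construction.

## 1. The problem and the result

Let $f:\mathbb R^d\to\mathbb R$ be $L$-Lipschitz with $f(0)-\inf f\le\Delta$. Let $\partial_\delta f(x)$ be the convex hull of the Clarke subgradients on the ball $B(x,\delta)$. A point $x$ is *$(\delta,\epsilon)$-stationary* if $\operatorname{dist}(0,\partial_\delta f(x))\le\epsilon$. By scaling, the problem depends only on
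$$d,\qquad N=\frac{\Delta}{\delta\epsilon},\qquad \rho=\frac L\epsilon .$$

A *value query* returns $f(x)$ exactly. A *first-order query* also returns $\nabla f(x)$, or some Clarke subgradient where $f$ is not differentiable. Let $Q_0$ and $Q_1$ be the least numbers of value queries and first-order queries with which a randomized algorithm finds a stationary point of every such $f$ with probability at least $2/3$. Algorithms are measurable and otherwise unrestricted. Deterministic algorithms need exponentially many queries [8, 9].

### Best previous results

- **First-order upper bounds.** Zhang et al. [2] and Davis et al. [3] proved $Q_1=\tilde O(N\rho^2)$; see also [4]. Davis et al. asked whether low dimension helps, and proved $Q_1=\tilde O(N\rho d)$.
- **First-order lower bound.** Kornowski [6] proved $\Omega(N\rho^2)$ for *zero-respecting* algorithms, in dimension $\Theta(N\rho^2)$, when $N\lesssim\rho^2$.
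- **Value upper bound.** Kornowski and Shamir [5] proved $Q_0=O(N\rho^2d)$.
- **Value lower bound.** Xia and Yuan [7] proved $Q_0=\Omega(d\min\{N,\rho^2\})$ in high dimension. They list as open problems the exact-value complexity, and whether linear dependence on $\Delta$ is optimal above some dimension threshold.

### New result

Throughout, $c,C>0$ denote absolute constants, $\ell=\log(2dN\rho)$, and $\tilde O$ hides powers of $\ell$.

**Theorem 1.** For all $d,N,\rho\ge1$,
$$Q_1=\tilde O\big(N\min\{d^2,\ \rho\sqrt d,\ \rho^2\}\big),\qquad Q_0=\tilde O\big(N\min\{d^2,\ \rho^2d\}\big).$$
If $N\ge C$, $\rho\ge C\sqrt{\log N}$ and $d\ge C\log^2(N\rho)$, then both bounds are tight:
$$Q_1\ge c\,\ell^{-5/2}N\min\{d^2,\ \rho\sqrt d,\ \rho^2\},\qquad Q_0\ge c\,\ell^{-5/2}N\min\{d^2,\ \rho^2d\}.$$

For $L=\Delta=1$, the complexities are as follows, up to logarithms.

| Dimension | First-order | Values only |
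|---|---|---|
| $d\le\epsilon^{-2/3}$ | $d^2/(\delta\epsilon)$ | $d^2/(\delta\epsilon)$ |
| $\epsilon^{-2/3}\le d\le\epsilon^{-2}$ | $\sqrt d/(\delta\epsilon^2)$ | $d^2/(\delta\epsilon)$ |
| $d\ge\epsilon^{-2}$ | $1/(\delta\epsilon^3)$ | $d/(\delta\epsilon^3)$ |

The upper bounds $Nd^2$ and $N\rho\sqrt d$ are new, as are both lower bounds. The other two upper bounds are those of [3, 5]. We do not determine the logarithmic factors, or the complexity outside the stated range. We count only queries, not computation.

### Ideas and their sources

Shamir [1] proved hardness for a stronger notion of stationarity using two ideas.

1. A function can look like a norm everywhere except in a hidden conical channel, whose entrance is visible only near the origin.
2. The decisive structure can be placed at a scale too fine for the given algorithm to resolve.

We use the first idea at many scales to build a maze that must be traversed in order. We use the second to make an exact gradient oracle behave as if most of its answers were erased.

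Organizing a lower bound as a chain of costly stages follows [6, 7]. Lemma 4 is a variant of the posterior-mean method for random maxima in [10]; see also [11]. The algorithms use the cutting-plane viewpoint of [3], the Steiner point bound of [12], and ideas from quantitative differentiation and linearity testing.

## 2. Lower bounds

Write $\bar z=z/|z|$ and fix $r=10^{-4}$. Our functions are maxima and minima of finitely many *pieces*. A piece is *active* where it attains these maxima and minima. Almost everywhere, the gradient is that of an active piece. A *rate* is a directional derivative.

If $|w|=1$ and $\langle\nabla f,w\rangle\le-\sigma$ almost everywhere on $B(x,r)$, then every element of $\partial_{r/2}f(x)$ has norm at least $\sigma$. This is how we rule out stationarity.

### 2.1 A maze of hidden channels

Let $H=2^K$ with $K\ge1$. Let $e_1,\dots,e_H$ be unit vectors in $\mathbb R^{d_0}$, called *keys*. A point $x$ consists of a time $t\in\mathbb R$ and blocks $z_\beta\in\mathbb R^{d_0}$ indexed by $\beta\in\{0,\dots,K\}\times\mathbb Z/32$. Block $\beta=(k,\cdot)$ has scale $R_\beta=2^k$.

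A *wall* is a pair $(k,i)$ with $k\ge0$, $1\le i\le H$ and $R=2^k$ dividing $i$. It uses the block $z=z_{(k,\,i/R\bmod 32)}$. With $s=t-i$, put
$$\tau_R(s)=\min\{4s,\ 2s+4R,\ 40R-4s\},\qquad o_R(s)=\min\{\tfrac12,\ \operatorname{dist}(s,[\tfrac32,5R])\},$$
$$W_{k,i}(x)=\tau_R(s)+\min\{\,|z|+o_R(s),\ \ 2|z|-4\langle e_i,z\rangle\,\}.$$
The two entries of the last minimum are the *norm piece* and the *channel piece*. The term $o_R$ opens and closes the channel's entrance. Note that $\tau_R\le16R$. Define
$$\pi(x)=t-\max\Big\{0,\ \ 4(t-H),\ \ \max_\beta(|z_\beta|-20R_\beta),\ \ \max_{k,i}W_{k,i}(x)\Big\}.$$
The pieces $|z_\beta|-20R_\beta$ are *barriers*. The function $\pi$ is $9$-Lipschitz, $\pi(0)=0$, and $\pi\le H$.

Let $\pi_j$ be obtained by deleting the channel pieces with $i>j$. Say that $x$ *avoids* $e_i$ if $\langle e_i,\bar z_\beta\rangle<1/8$ for every nonzero block.

**Lemma 2.**

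(a) If $\pi(x)\le H-1$, there is $w$ with $|w|\le C\sqrt K$ and $\langle\nabla\pi,w\rangle\ge1$ almost everywhere on $B(x,r)$.

(b) If $x$ avoids all $e_i$ with $i>j$, then $\pi(x)\le j+4$ and $\min\{\pi(x),j-5\}=\min\{\pi_j(x),j-5\}$.

*Proof.* (a) An active wall is at least its block's barrier, which forces $-6R<s<16R$. Walls sharing a block start at least $32R$ apart. So each block has at most one wall that is active somewhere in the ball. Let $e$ be its key, or any unit vector if there is none. Let $z$ be the block at the center $x$. Choose $w_\beta$ as follows.

1. Suppose $|z|\le1/20$. The barrier is inactive. If the norm piece is active somewhere in the ball, call the block *locked* and put $w_\beta=0$. Otherwise put $w_\beta=e$.
2. Suppose $|z|>1/20$ and $\langle e,\bar z\rangle\le3/4$. Put $w_\beta=e-\bar z$. At the center, $|z|$ has rate $-(1-\langle e,\bar z\rangle)$, and the channel piece has six times this rate.
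3. Suppose $1/20<|z|\le19R$ and $\langle e,\bar z\rangle>3/4$. Only the channel piece can be active. Put $w_\beta=e$.
4. Suppose $|z|>19R$ and $\langle e,\bar z\rangle>3/4$. The wall is negative throughout the ball, so only the barrier can be active. Put $w_\beta=-\bar z$.

The channel piece has rate at most $-2$ along $e$. Hence every active piece of an unlocked block has rate at most $-1/5$ along $w_\beta$, throughout the ball.

In a locked block, some point of the ball satisfies $o_R(s)\le5(1/20+r)<1/2$, so $1<s<5R+1/2$. At that point the wall is at least $4$. Throughout the ball $s<6R$, so $\partial_tW_{k,i}\ge2$.

Every piece of $-\pi$ has $t$-derivative at most $6$ in absolute value. There are two cases.

- The piece $0$ is active somewhere in the ball. Then no block is locked. The piece $4(t-H)$ is inactive because $\pi(x)\le H-1$. Take $w_t=1/40$.
- The piece $0$ is nowhere active in the ball. Take $w_t=-1/40$.

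In both cases every active piece of $-\pi$ has rate at most $-1/40$. Multiply $w$ by $40$.

(b) For $i>j$ the channel piece is at least $\frac32|z|$, so $W_{k,i}\ge\tau_R(s)$.

If $t<j+4$, then $\pi\le t<j+4$. Otherwise choose $R=2^k$ with $4R\le t-j<8R$, and let $i$ be the first multiple of $R$ above $j$. Then $3R\le t-i<8R$. If $i\le H$, then $W_{k,i}\ge8R$. If $i>H$, then $4(t-H)\ge12R$. In either case $\pi(x)\le j$.

We always have $\pi\ge\pi_j$. Suppose $\pi(x)>\pi_j(x)$. Then the maximum in $\pi_j$ is attained by a wall with $i>j$ whose deleted channel piece is below its norm piece. Thus $o_R(s)>0$ and $|z|<1$, and the maximum is less than $\tau_R(s)+3/2$. Since the maximum is nonnegative, $s<11R$.

Suppose $s>5R$. If $k<K$, let $i'\in\{i,i+R\}$ be the multiple of $2R$. Then
$$\tau_{2R}(t-i')\ge\min\{4s-4R,\ 2s+6R,\ 80R-4s\}=2s+6R\ge\tau_R(s)+2,$$
contradicting maximality. If $k=K$, the piece $4(t-H)=4s$ gives the same contradiction.

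So $s<3/2$, and $\pi_j(x)>i+s-4s-3/2>j-5$. ∎

### 2.2 Gates

We now obstruct the maze at $n$ places. Choose $H\in[64n,128n)$ and put $p=\pi(x)/10$. Add a variable $h\in\mathbb R^{d_1}$.

For $j\le n$ and $i\le m$, draw independent vectors $a_{j,i}\sim\mathcal N(0,\frac m{d_1}I)$. Put
$$v_j=\frac1m\sum_ia_{j,i},\qquad \phi_j(h)=\max_i\langle a_{j,i},h\rangle-2\min_i\langle a_{j,i},h\rangle,\qquad\psi_j(h)=\langle v_j,h\rangle.$$
Let $\lambda=10^{-3}$ and $M=6\sqrt m$. If $d_1\ge Cm\log(2nm)$, Gaussian tail bounds show that with probability at least $0.99$,
$$|a_{j,i}|\le2\sqrt m,\qquad|\langle a_{j,i},v_l\rangle-\mathbf 1_{j=l}|\le\lambda^2\qquad\text{for all }i,j,l.\tag{1}$$

The $j$th *gate* is the interval $I_j=[5j,5j+1]$. Define continuous nondecreasing functions of $p$ as follows.

- $\alpha=5j$ on $I_j$. It is linear between consecutive gates, and has slope $1$ before the first gate and after the last. Thus $\alpha(p)\le p\le\alpha(p)+1$.
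- $b_j(p)=p$ for $p\le5j-4$, and $b_j(p)=5j-2+M(\alpha(p)-5j)$ for $p\ge5j$. It is linear in between.
- $\tilde b_j(p)=p$ for $p\le5j+1$, and $\tilde b_j(p)=5j+1+M(\alpha(p)-5j)$ afterwards.

The hard function is
$$F(x,h)=\max\Big\{\lambda|h|-\alpha(p),\ \ \max_j[\phi_j(h)-b_j(p)],\ \ \max_j[\psi_j(h)-\tilde b_j(p)]\Big\}.$$
It satisfies $F(0)=0$ and $F\ge-13n$. Under (1) it is $3M$-Lipschitz.

**Lemma 3.** Assume (1) and $\pi(x)\le H-1$. For every $h$, there is a unit direction along which $F$ has rate at most $-\sigma$ almost everywhere on $B((x,h),r)$, where $\sigma=c/\sqrt{\log(2n)}$.

*Proof.* Call $\lambda|h|-\alpha(p)$ the *base piece*. Every other piece has the form $\langle g,h\rangle-b(p)$ with $|g|\le M$. Its *index* is the $l$ for which it comes from $\phi_l$ or $\psi_l$.

Lemma 2 gives $w_x$ with $|w_x|\le C\sqrt K$ along which $p$ has rate at least $1$. No piece increases along $w_x$. The following *sloped* pieces decrease at rate at least $1/2$:

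- every piece, at points where $p$ is outside the gates;
- the pieces of $\phi_l$ with $l>j$ and of $\psi_l$ with $l\ge j$, at points where $p\in I_j$.

If the ball meets no gate, use $(w_x,0)$. Otherwise it meets exactly one gate $I_j$. We will find $w_h$ with $|w_h|\le4$ along which all active pieces have rate at most $3$, and all active unsloped pieces have rate at most $-\lambda/2$. Normalizing $(8w_x,w_h)$ then proves the lemma.

A piece active at $(x',h')$ is at least the base piece, so
$$\langle g,h'\rangle\ge\lambda|h'|+b(p')-\alpha(p').$$
We always have $b-\alpha\ge-2$. For index $l<j$, we have $\alpha-5l\ge3$ throughout the ball, so $b-\alpha\ge3(M-1)-2\ge M$. Thus any piece active somewhere in the ball satisfies, at the center,
$$\langle g,h\rangle\ge-2-Mr\quad(l\ge j),\qquad\langle g,h\rangle\ge\lambda|h|+M/2\quad(l<j).\tag{2}$$

Put $w^0=v_j-h/(|h|+M)$. By (1) and (2), active pieces have the following rates along $w^0$:

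- at most $-0.6$ for pieces of $\phi_j$;
- at most $3\lambda^2-\lambda$ for pieces of index $l<j$;
- at most $2$ for all other pieces.

If the base piece is never active in the ball at a point with $p\in I_j$, take $w_h=w^0$.

Otherwise it is active at some $(x',y)$ with $p(x')\in I_j$. Then $\phi_j(y)\le\lambda|y|-2$, and $\phi_l(y),\psi_l(y)\le\lambda|y|+1$ for all $l\ge j$. Also,
$$\phi_l(y)+\psi_l(y)\ge\max_i\langle a_{l,i},y\rangle-\min_i\langle a_{l,i},y\rangle\ge0.$$
Taking $l=j$ gives $2\lambda|y|\ge1$. Hence $\phi_l(y),\psi_l(y)\le3\lambda|y|$ for $l\ge j$. The display now gives $|\langle a_{l,i},\bar y\rangle|\le9\lambda$. So $|\langle g,\bar y\rangle|\le27\lambda$ for every piece of index at least $j$.

Take $w_h=w^0-\bar y$. The new term changes the rates of these pieces by at most $27\lambda$. It only helps active pieces of index $l<j$, because (2) gives $\langle g,y\rangle>0$. Finally, $\langle\bar y,w_h\rangle\le3\lambda-1$ and $|y|\ge500$. So the base piece has rate at most $-\lambda/2$ throughout the ball. ∎

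### 2.3 Each gate is expensive

Let $q\in[0,1]$. The *$q$-oracle* for $F$ always returns the exact value. On an independent coin toss of probability $q$, it also returns the gradient. With $m/0=\infty$, set
$$T_0=1+\Big\lfloor c\min\Big\{\frac{md_1}{\log(2m)},\ \frac mq\Big\}\Big\rfloor .$$

**Lemma 4.** Consider one gate, with vectors $a_1,\dots,a_m$ and mean $v$. Suppose a query $h$ reveals the maximum and minimum of $\langle a_i,h\rangle$ and the first indices attaining them. With probability $q$ it also reveals those two vectors. If $d_1\ge C\log(2T_0)$, then with probability at least $19/20$, no nonzero query among the first $T_0$ has $\langle v,\bar h\rangle\ge\lambda$.

*Proof.* Write $a_i=\sqrt{m/d_1}\,X_i$, so that $X=(X_i)$ is standard Gaussian. Fix the algorithm's seed and the coins. Let $\mathcal T$ be the first $T=T_0-1$ answers, and suppose $B$ of them reveal vectors. Put $\mu=\mathbb E[X\mid\mathcal T]$.

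Given $\mathcal T$, the $X_i$ are independent, and each is a standard Gaussian on an affine subspace restricted to a convex set. This follows by induction. Revealing an extremum and its index imposes a linear equation on one factor and a separate linear inequality on each other factor. Revealing a vector fixes one factor. Consequently,
$$\mathbb E\langle\mu_i,\mu_{i'}\rangle=\mathbb E\langle X_i,X_{i'}\rangle=0\quad(i\ne i'),\qquad\mathbb E\big|\mathbb E[v\mid\mathcal T]\big|^2=\frac{\mathbb E|\mu|^2}{md_1}.$$

Let $\theta=\mu/|\mu|$, extended measurably to a unit vector on all formal transcripts. Then $\mathbb E|\mu|^2\le\mathbb E\langle\theta,X\rangle^2$.

For each index sequence $\iota\in[m]^{2T}$, run the interaction using those indices, whether or not they are extremal. This run makes at most $k=2T+2d_1B$ adaptive linear measurements and produces a vector $\theta_\iota$. Count $\theta_\iota$ as one more measurement and orthogonalize. It follows that $\langle\theta_\iota,X\rangle^2$ is stochastically dominated by $\chi^2_{k+1}$. Therefore
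$$\mathbb E|\mu|^2\le4\log\sum_\iota\mathbb E e^{\langle\theta_\iota,X\rangle^2/4}\le8T\log m+2(k+1).$$
Average over the coins, using $\mathbb EB=qT$. For small $c$, Markov's inequality gives $|\mathbb E[v\mid\mathcal T]|<\lambda/2$ with probability at least $39/40$.

The posterior is $1$-strongly log-concave on its affine support, so its unit linear functionals have upper tails at most $e^{-s^2/2}$ about their means [15]. Each of the $T_0$ queries is determined by $\mathcal T$. Each therefore satisfies $\langle v-\mathbb E[v\mid\mathcal T],\bar h\rangle\ge\lambda/2$ with probability at most $e^{-\lambda^2d_1/8}$. A union bound finishes the proof. ∎

Now draw the keys independently and uniformly from the sphere. Call an algorithm *generic* if, given the instance, its queries almost surely miss any prescribed Lebesgue-null set.

**Lemma 5.** Suppose $\min\{d_0,d_1/m\}\ge C\log(2nmT_0)$. Consider an algorithm making at most $nT_0/2-1$ queries to the $q$-oracle. Assume that $q=0$ or that the algorithm is generic. With probability at least $0.85$, its output satisfies $\pi(x)\le H-1$.

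*Proof.* Let $F_j$ be obtained from $F$ by deleting $\phi_l$ for $l>j$ and $\psi_l$ for $l\ge j$, and replacing $p$ by $\min\{\pi_{50j+5}/10,\,5j\}$.

Call $(x,h)$ *$j$-blind* if $x$ avoids all keys beyond $50j+5$, and either $h=0$ or $\phi_l(h),\psi_l(h)<\lambda|h|$ for all $l>j$.

Suppose $(x,h)$ is $j$-blind, and that $h=0$ or $\psi_j(h)<\lambda|h|$. By Lemma 2(b), $p<5j+1$, so the deleted pieces are at most the base piece. The retained pieces are constant in $p$ on $I_j$. The second part of Lemma 2(b) then gives $F(x,h)=F_j(x,h)$.

If $h$ and all blocks are nonzero, these conditions are open, so the equality holds in a neighborhood. Outside a null set, the answer for $F_j$ can be computed from the first $50j+5$ keys, the first $j-1$ gates, and one query of Lemma 4 to gate $j$. For values, no null set is needed.

Count the output as a last query, and simulate the algorithm in stages. Stage $j$ answers according to $F_j$ and ends after $T_0$ answers. It ends *early* if it receives $h\ne0$ with $\psi_j(h)\ge\lambda|h|$. That query is passed on to stage $j+1$.

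By Lemma 4, each stage ends early with probability at most $1/20$. To run out of stages, at least $n/2$ stages must end early. This has probability at most $1/10$.

Condition on a query being answered in stage $j$, and on the query itself. The later keys and gates still have their original law. So the query fails to be $j$-blind with probability at most
$$32(K+1)He^{-cd_0}+2nme^{-cd_1/m}.$$
Summed over all queries, this is at most $0.05$.

Outside these events, the simulation agrees with the true interaction, and the output has $\pi\le50n+9\le H-1$. ∎

### 2.4 Erasing gradients below the algorithm's resolution

We now reduce an exact first-order oracle to the $q$-oracle, at the price of a factor $1/q$ in the Lipschitz constant.

Let $q>0$. Write $y=(x,h)\in\mathbb R^{d-1}$ and add one coordinate $s$. Fix a first-order algorithm $\mathcal A$ on $\mathbb R^d$ making $T$ queries. We may assume that its queries are distinct for every sequence of answers.

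Put $\chi(\theta)=q^{-1}\mathbf 1\{\theta\bmod1<q\}$ and $\omega(\theta)=\int_0^\theta(\chi-1)$. The function $\omega$ is periodic and $|\omega|\le1$. Draw three independent objects.

- A shift $\zeta$, uniform in $B(0,1/M)\subset\mathbb R^{d-1}$.
- A mask $P(u)=\kappa e^{-|u|^2}\sum_{|\nu|\le2T}g_\nu u^\nu$, with independent standard Gaussians $g_\nu$. Choose $\kappa>0$ so that, with probability $0.99$, both $|P|$ and $|\nabla P|$ are everywhere at most $\sigma/10$.
- A phase $\Theta_\eta(u)=\sum_{k\in\mathbb Z^d}\xi_k\,\varphi(u/\sqrt\eta-k)$, with independent uniform $\xi_k\in[0,1]$. Here $\varphi$ is smooth, equals $1$ on $[-\frac12,\frac12]^d$, and is supported in $(-1,1)^d$.

By Hermite interpolation, the values and gradients of $P$ at any $T$ distinct points have a nondegenerate Gaussian density. At any $T$ fixed distinct points, the values of $\Theta_\eta$ are independent and uniform modulo $1$ once $\eta$ is small. Define
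$$f_\eta(y,s)=F(y+\zeta)+\eta\,\omega\Big(\frac{F(y+\zeta)-s}{\eta}+\Theta_\eta(y,s)\Big)+P(y,s).$$
With $\chi$ evaluated at the argument of $\omega$, we have almost everywhere
$$\nabla f_\eta=(\chi\nabla F,\ 1-\chi)+\nabla P+O_{d,q}(\sqrt\eta).\tag{3}$$

Define a $q$-oracle algorithm $\mathcal A'$ as follows. It draws $\zeta$ and $P$ and runs $\mathcal A$. When $\mathcal A$ asks for $(y,s)$, it queries $y+\zeta$. It answers with value $F+P$ and gradient $(\chi\nabla F,1-\chi)+\nabla P$, where $\chi=1/q$ if it received $\nabla F$ and $\chi=0$ otherwise. When $\mathcal A$ outputs $(y,s)$, it outputs $y+\zeta$.

**Lemma 6.** The algorithm $\mathcal A'$ is generic. As $\eta\to0$, the joint law of the instance, $\zeta$ and the output of $\mathcal A$ on $f_\eta$ converges in total variation to its law inside $\mathcal A'$.

*Proof.* Fix the instance and the seed of $\mathcal A$. A sequence of answers $\mathbf a\in\mathbb R^{(d+1)T}$ determines distinct query points $\mathbf u(\mathbf a)$. Let $\gamma_{\mathbf u}$ be the joint density of the values and gradients of $P$ at $\mathbf u$.

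Suppose the answers are those of $P$ plus a fixed function $\mathbf j$ of the query points. Multiplying successive conditional Gaussian densities shows that the answers have density
$$\mathbf a\longmapsto\gamma_{\mathbf u(\mathbf a)}\big(\mathbf a-\mathbf j(\mathbf u(\mathbf a))\big).\tag{4}$$
Given $\zeta$, the real experiment averages (4) over $\Theta_\eta$, and $\mathcal A'$ averages it over the coins. In particular, $(\zeta,\mathbf a)$ has a density. The queries of $\mathcal A'$ have the form $y(\mathbf a)+\zeta$, so Fubini's theorem shows that $\mathcal A'$ is generic.

The function $F$ is semialgebraic, hence $C^1$ outside a closed null set. For almost every $(\zeta,\mathbf a)$, all the shifted query points lie outside this set. For small $\eta$, their phases are independent and uniform, so the factors $\chi$ have exactly the law used by $\mathcal A'$. The remaining differences in $\mathbf j$ tend to zero uniformly.

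Since $\gamma_{\mathbf u}$ is bounded and continuous, the densities converge almost everywhere. Scheffé's lemma gives convergence in total variation. Dominated convergence lets us average over the instance and the seed. ∎

### 2.5 Proof of the lower bounds

Assume (1) and the bound on $P$, and take $\eta$ small. Then $f_\eta$ is $C\sqrt m/q$-Lipschitz and has initial gap at most $Cn$.

Suppose $\langle\nabla F,w\rangle\le-\sigma$ near $y+\zeta$, as in Lemma 3. Along $(w,-\sigma)$, the leading term of (3) has rate at most
$$-\chi\sigma-(1-\chi)\sigma=-\sigma.$$
Hence $(y,s)$ is not $(r/2,\sigma/2)$-stationary for $f_\eta$.

By Lemmas 3, 5 and 6, for every first-order algorithm making at most $nT_0/2-1$ queries, one such function makes it fail with probability at least $0.8$. For value queries, use $F$ itself and $q=0$; the Lipschitz constant is then $C\sqrt m$.

Rescale so that $(r/2,\sigma/2)$ becomes $(\delta,\epsilon)$. The gap becomes at most $C\delta\epsilon\,n\sqrt{\log2n}$. The Lipschitz constant becomes at most $C\epsilon\sqrt{m\log2n}$, divided by $q$ in the first-order case. Both constraints are met by
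$$n=\Big\lfloor\frac{cN}{\sqrt{\log N}}\Big\rfloor,\qquad\rho'=\frac{c\rho}{\sqrt{\log N}},\qquad m=\Big\lfloor\min\Big\{\rho'^2,\frac{cd}\ell\Big\}\Big\rfloor,$$
with $q=\sqrt m/\rho'$ in the first-order case.

Give about half of the coordinates to the maze, so that $d_0\ge cd/\log N$ and $d_1\ge d/3$. The hypotheses of Theorem 1 ensure $n\ge4$, $m\ge1$, and the dimension condition of Lemma 5. Finally,
$$\frac{md_1}{\log2m}\ge\frac{c\min\{d^2,\rho^2d\}}{\ell^2},\qquad\rho'\sqrt m\ge\frac{c\min\{\rho\sqrt d,\rho^2\}}{\ell}.$$
Substituting into $nT_0$ gives both lower bounds. ∎

## 3. Upper bounds

Scale so that $L=\delta=1$ and $\epsilon=1/\rho$. A *descent routine* at $x$ either finds a point with value at most $f(x)-\epsilon/32$ or gives up. If $x$ is not stationary, it must give up with probability at most $1/2$.

Given such a routine, try it $O(\log2N)$ times at the current point. Move if an attempt succeeds, and otherwise output the point. There are at most $32N$ moves, and a union bound gives success probability $2/3$. It therefore suffices to give routines using $\tilde O(\rho\sqrt d)$ first-order queries and $\tilde O(d^2)$ value queries.

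Translate so that $x=0$, and assume that it is not stationary. By separation, some unit vector $v$ satisfies
$$\langle u,v\rangle\ge\epsilon\qquad\text{for all }u\in\partial_1f(0).\tag{5}$$
Each routine gives up if it exceeds its budget or if one of its steps is undefined.

### 3.1 Descent with $\tilde O(\rho\sqrt d)$ first-order queries

Let $Z$ be standard Gaussian. The Steiner point of a compact convex set $\mathcal K$ with support function $h_{\mathcal K}$ is
$$\mathbb E[Zh_{\mathcal K}(Z)]=\mathbb E[\nabla h_{\mathcal K}(Z)]\in\mathcal K.$$
Over $T$ steps of a nested sequence starting at the unit ball, it moves a total distance of at most $C\sqrt{d\log2T}$ [12].

For completeness, here is the proof. The decrements $D_t$ of the support function satisfy $0\le D_t(Z)\le2|Z|$ and $\sum_t\mathbb ED_t\le\sqrt d$. For any unit vector $e$, truncating $\langle Z,e\rangle$ gives $\mathbb E[\langle Z,e\rangle D_t]\le C\sqrt{\log2T}\,\mathbb ED_t+\sqrt d/T$. Take $e$ along the $t$th move and sum.

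Start with $\mathcal K_0=B(0,1)$. In round $t$, let $g_t$ be the Steiner point of $\mathcal K_{t-1}$. If $f(-g_t/2)\le f(0)-\epsilon/8$, return $-g_t/2$. Otherwise draw $b$ uniformly from $B(0,\epsilon/16)$ and $\theta$ uniformly from $[0,1]$. Set
$$u_t=\nabla f(b-\theta g_t/2),\qquad\mathcal K_t=\mathcal K_{t-1}\cap\{w:\langle u_t,w\rangle\ge\epsilon\}.$$
The gradient exists almost surely, and $v\in\mathcal K_t$ by (5). Conditionally on the past,
$$\mathbb E\langle u_t,g_t\rangle=2\,\mathbb E[f(b)-f(b-g_t/2)]\le\epsilon/2.$$
Since $g_{t+1}\in\mathcal K_t$, we have $|g_{t+1}-g_t|\ge\epsilon-\langle u_t,g_t\rangle$. So each unsuccessful round moves the Steiner point by at least $\epsilon/2$ in expectation.

The probability of $T$ unsuccessful rounds is therefore at most $C\sqrt{d\log2T}/(\epsilon T)$. This is at most $1/2$ for some $T=O(\rho\sqrt{d\log(2d\rho)})$. ∎

### 3.2 Descent with $\tilde O(d^2)$ value queries

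We search for $v$ by the center-of-gravity method. If the centroid is not a descent direction, we find a tiny segment on which it fails and around which $f$ is almost affine. Regression near that segment gives an accurate cut.

Put $\Lambda=\log(d\rho)+C_0$, with $C_0$ a large constant. Let $D=\lceil d\Lambda^8\rceil$ and $\nu=\lceil D\Lambda^3\rceil$. *With overwhelming probability* (w.o.p.) means with failure probability at most $e^{-c\Lambda^2}$. This permits union bounds over $\operatorname{poly}(d,\Lambda)$ events.

All queries below lie in $B(0,1)$ w.o.p. In the analysis we may therefore replace $f$ by
$$y\longmapsto\min_{|z|\le1}\Big[f(z)+\max_{u\in\partial_1f(0)}\langle u,y-z\rangle\Big].$$
This function is $1$-Lipschitz, agrees with $f$ on the ball, and has all its gradients in $\partial_1f(0)$. By (5), the function
$$E(y,s)=f(y)-\epsilon s/2$$
is then nondecreasing along $(v',1)$ for every $v'\in B(v,\epsilon/2)$.

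Start with $\mathcal K=B(0,2)$. Let $g$ and $\Sigma$ be the centroid and covariance of the current body. We use two standard facts.

- Every $v'\in\mathcal K$ satisfies $|\Sigma^{-1/2}(v'-g)|\le d+1$ [13].
- A halfspace containing a point $y$ with $|\Sigma^{-1/2}(y-g)|\le t$ contains at least a fraction $1/e-t$ of the volume of $\mathcal K$ [14].

If $f(-g/4)\le f(0)-\epsilon/32$, return $-g/4$. Otherwise cut $\mathcal K$ using the following proposition.

**Proposition 7.** With $\tilde O(d)$ value queries, one can find a halfspace that w.o.p. retains at most $3/4$ of the volume of $\mathcal K$. It retains each fixed $v'\in\mathcal K\cap B(v,\epsilon/2)$ w.o.p.

After $Cd\Lambda$ cuts, the remaining volume would be less than half that of $B(v,\epsilon/2)$. By Fubini's theorem and Markov's inequality, at least half of that ball survives w.o.p. So the routine returns a descent point earlier, having used $\tilde O(d^2)$ queries. It remains to prove Proposition 7.

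#### Step 1: Search for steep segments

A *segment* $I$ runs from $(y,s)$ to $(y,s)+|I|(w,1)$. We call $|I|>0$ its length and $w$ its direction. Its *slope* is the increment of $E$ divided by $|I|$. With $\Gamma=\Lambda^{-3}\Sigma^{1/2}$, define coordinates around $I$ by
$$I[z,t]=(y,s)+|I|\,(tw+\Gamma z,\ t).$$

Draw $b$ uniformly from $B(0,\epsilon/64)$. The segment from $(b-g/4,0)$ to $(b,1/4)$ has slope at most $-\epsilon/4$. Bisect it $O(\Lambda)$ times, keeping a half of smaller slope, until its length is at most $e^{-4\Lambda}$.

We maintain a segment $I$ of slope at most $-a$, starting with this one and $a=\epsilon/4$. A segment is *steep* if its slope is below $-2a$.

A *trial* independently draws standard Gaussians $Z_0,Z,Z'$ and uniform variables $t_0\in[.01,.02]$, $t\in[.01,.98]$ and $k\in\{1,\dots,D\}$. Let $J_0$ run from $I[Z_0,t_0]$ to $I[Z_0,t_0+.97]$. Let $J_i$ be a uniformly random half of $J_{i-1}$, and put $J=J_k$. Using $O(1)$ queries, the trial checks these segments:

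1. those joining the start of $I$ to the start of $J_0$, and the end of $J_0$ to the end of $I$;
2. the segment $J$;
3. for each $A\in\{J[Z,t],J[Z',.99],J[Z,.01],J[Z,.98]\}$, those joining the start of $J$ to $A$, and $A$ to the end of $J$;
4. the two halves of the *chord* from $J[Z,t]$ to $J[Z',.99]$.

A *round* consists of $\nu$ trials. If it finds a steep segment, replace $I$ by that segment, double $a$, and start another round. Otherwise stop.

Each replacement adds to the direction $\Gamma$ times a linear combination of that trial's Gaussians, with coefficients at most $100$ in absolute value. Since $\operatorname{tr}\Sigma\le4$, w.o.p. every Gaussian we draw satisfies
$$|\Sigma^{1/2}Z|\le C\Lambda,\qquad|Z|\le C\Lambda\sqrt d.\tag{6}$$
Under (6), directions have norm at most $3$ during the first $O(\Lambda)$ rounds. Slopes are then at least $-4$, so there are only $O(\Lambda)$ rounds. All queries stay within $C\Lambda e^{-4\Lambda}$ of the bisected segment. The final direction is
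$$w=g+\Gamma W,\qquad|W|\le C\Lambda^2\sqrt d.$$
W.o.p., the final state also satisfies
$$\Pr(\text{a trial finds a steep segment})\le10^{-3}/D.\tag{7}$$

#### Step 2: Few steep segments force near-linearity

For a segment $J$, let $G(z,t)$ be $(E(J[z,t])-E(J[0,0]))/(a|J|)$, clipped to $[-2,2]$. Let $G^-(z,t)=\frac12(G(z,t)-G(-z,t))$. With $Z$ and $t$ distributed as in a trial, define
$$\gamma=\mathbb E[G(Z,.98)-G(Z,.01)],\qquad u_*=\mathbb E[ZG(Z,.99)],$$
$$\mathcal R(u)=\mathbb E\big(G^-(Z,t)-\langle u,Z\rangle\big)^2+\mathbb E\big(G^-(Z,.99)-\langle u,Z\rangle\big)^2.$$

**Lemma 8.** Under (7), the segment $J$ of a trial satisfies $\gamma\le-0.3$ and $\mathcal R(u_*)\le C\Lambda/D$ with probability at least $1/20$.

*Proof.* Measure slopes in units of $a$. For a segment of slope $s$, put $V=1/(3+\max\{s,-2\})$. This lies in $(0,1]$ and is convex in $s$ on $[-2,\infty)$.

*The slope often stays negative.* Unless a segment in item 1 is steep, $J_0$ has slope at most $-0.9$. So $\mathbb EV(J_0)\ge0.475$. The slope of a segment is the average of the slopes of its halves. Hence
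$$\mathbb EV(J_i)\ge\mathbb EV(J_{i-1})-2\Pr(J_i\text{ is steep}).$$
By (7), these probabilities sum to at most $10^{-3}$, so $\mathbb EV(J)\ge0.47$. Since $V\le0.4$ for slopes above $-1/2$, the segment $J$ has slope at most $-1/2$ with probability at least $0.07$.

*The chord is usually almost affine.* Let $C_k$ be the chord built on $J_k$ from $(Z,Z',t)$. Let $\mathrm{gap}_k$ be the average of $V$ over its two halves, minus $V(C_k)$.

Each half has the same direction and length as $C_{k+1}$. In the coordinates of $I$, it differs from $C_{k+1}$ by a translation of size $O(2^{-k}(1+|Z|+|Z'|))$. This translation does not depend on $(Z_0,t_0)$. Averaging over $(Z_0,t_0)$ first shows that the two laws differ in total variation by at most $C2^{-k}\sqrt d$. Thus
$$\mathbb E\,\mathrm{gap}_k\le\mathbb EV(C_{k+1})-\mathbb EV(C_k)+\min\{1,C2^{-k}\sqrt d\}.$$
Telescoping gives $\mathbb E\,\mathrm{gap}_k\le C\Lambda/D$ for uniformly random $k$. The gap is nonnegative unless a half is steep, and it is always at least $-1$.

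Suppose that the trial finds nothing steep and that $J$ has slope at most $-1/2$. At each point of item 3, with time coordinate $t_A$, the unclipped value of $G$ lies in $[-2t_A,\ -\frac12+2(1-t_A)]$. These four values are therefore not clipped, and $G(Z,.98)-G(Z,.01)\le-0.44$.

Moreover, both halves of the chord have slopes in $[-2,802]$, where $V$ is strongly convex. Hence $\mathrm{gap}_k\ge cX^2$, where
$$X=G(Z,t)+G(Z',.99)-2G\Big(\frac{Z+Z'}2,\frac{t+.99}2\Big).$$
Clipping the midpoint value can only decrease $|X|$. Since $|X|\le8$ always, (7) gives
$$\mathbb E\big[X^2\,\mathbf 1\{J\text{ has slope}\le-\tfrac12\}\big]\le C\Lambda/D.$$
By Markov's inequality, with probability at least $0.05$ the segment $J$ has three properties: its slope is at most $-1/2$, $\mathbb E[X^2\mid J]\le C\Lambda/D$, and the conditional probability of a steep segment is at most $0.01$. Such a $J$ has $\gamma\le-0.3$.

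*From chords to linearity.* Fix $J$ and $t$. Let $A_i$ and $B_i$ be the degree-$i$ Hermite components of $G(\cdot,t)$ and $G(\cdot,.99)$. The last term of $X$ depends only on $Z+Z'$. Conditioning on $(Z+Z')/\sqrt2$ multiplies degree $i$ by $2^{-i/2}$. Therefore
$$\mathbb EX^2\ge\sum_{i\ge1}\big(\|A_i\|^2+\|B_i\|^2-2^{-i}\|A_i+B_i\|^2\big)\ge\tfrac12\|A_1-B_1\|^2+\tfrac12\sum_{i\ge2}\big(\|A_i\|^2+\|B_i\|^2\big).$$
Since $B_1(z)=\langle u_*,z\rangle$, averaging over $t$ gives $\mathcal R(u_*)\le2\,\mathbb E[X^2\mid J]$. ∎

#### Step 3: Produce a valid cut

Draw a fresh $J$. Compute the least-squares linear fit $u_0$ to $\nu$ samples of $G^-(Z,.99)$. Using $\nu$ fresh samples, estimate $\mathcal R(u_0)$ and $\gamma$ by their empirical means, and compute
$$\hat u=u_0+\frac1\nu\sum_{i=1}^\nu Z_i\big(G^-(Z_i,t_i)-\langle u_0,Z_i\rangle\big).$$
Accept if $|u_0|\le3$ and the two estimates are at most $\Lambda^2/D$ and $-0.25$, respectively. The cut retains the points $v'$ satisfying
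$$\langle\hat u,\Gamma^{-1}(v'-w)\rangle\ge0.1.\tag{8}$$

W.o.p., each matrix $\nu^{-1}\sum Z_iZ_i^\top$ has its eigenvalues in $[1/2,2]$. Then $|u_0-u_*|^2$ is at most twice the empirical squared residual of $u_*$. By Markov's and Hoeffding's inequalities, a segment as in Lemma 8 is accepted with probability at least $1/2$. Trying $\lceil\Lambda^2\rceil$ candidates therefore gives an acceptance w.o.p. The total cost of the cut is $\tilde O(d)$.

If $|u_0|\le3$, the residuals are at most $C\Lambda$ w.o.p., and truncating them there changes their moments negligibly. Chernoff bounds show that w.o.p. an accepted candidate satisfies
$$\mathcal R(u_0)\le4\Lambda^2/D,\qquad\gamma\le-0.2.\tag{9}$$

Fix $v'\in\mathcal K\cap B(v,\epsilon/2)$ and put $\theta=\Gamma^{-1}(v'-w)$, so that $|\theta|\le Cd\Lambda^3$. Clipping preserves monotonicity, so $\partial_tG+\langle\nabla_zG,\theta\rangle\ge0$ almost everywhere. For $u=\mathbb E[ZG(Z,t)]$, Gaussian integration by parts gives
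$$\langle u,\theta\rangle\ge-\gamma/0.97\ge0.2.$$

Given $J$ and $u_0$, the estimator $\hat u$ is unbiased for $u$. Under (9), the summands in $\langle\hat u,\theta\rangle$ have second moment at most $C|\theta|^2\Lambda^4/D$. They are at most $C|\theta|\Lambda^2$ in absolute value w.o.p. Bernstein's inequality gives, w.o.p.,
$$|\langle\hat u-u,\theta\rangle|\le C|\theta|\Big(\frac{\Lambda^3}{\sqrt{D\nu}}+\frac{\Lambda^4}\nu\Big)<0.1.$$
So (8) retains $v'$.

#### Step 4: The cut removes volume

The cut is based at $w=g+\Gamma W$ rather than at $g$, so we must bound $\langle\hat u,W\rangle$. We first show that, w.o.p.,
$$|\langle u_*,W\rangle|\le\Lambda^2|u_*|+0.01.\tag{10}$$

Let $Y\in\mathbb R^d$ be the spatial part of $J[0,.99]$. Then $u_*=U(Y,o)$ for some $|o|\le16\rho$, where
$$U(Y,o)=\mathbb E\Big[Z\operatorname{clip}\Big(\frac{f(Y+|J|\Gamma Z)-f(Y)}{a|J|}+o\Big)\Big].$$
The function $U$ is $1$-Lipschitz in $o$. Round $o$ to a grid of mesh $e^{-2\Lambda}$. This leaves $e^{O(\Lambda)}$ possibilities and costs less than $0.01$ in (10).

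Draw all random variables for this cut in advance. A run is then specified by its discrete decisions: the bisection choices, the segment selected in each round, and the accepted candidate. There are $e^{O(\Lambda^2)}$ decision sequences.

Fix one decision sequence, one grid value $o$, and all non-Gaussian draws except $b$. Then $a$ and $|J|$ are fixed. The vector $W$ is centered Gaussian with covariance at most $C\Lambda I$. Also $Y=b+y_0+y_1$, where $y_0$ is fixed and $y_1$ depends only on the Gaussians. Under (6), $|y_1|\le\epsilon/(64d)$ for every decision sequence.

Given Gaussians satisfying (6), the density of $Y$ is thus at most $e$ times the uniform density on $B(y_0,(1+1/d)\epsilon/64)$. If $Y$ had that uniform law independently of $W$, a Gaussian tail bound would apply. Hence
$$\Pr\big(|\langle U(Y,o),W\rangle|>\Lambda^2|U(Y,o)|\ \text{ and (6) holds}\big)\le2e\cdot e^{-c\Lambda^3}.$$
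A union bound over decision sequences and grid values proves (10).

By (9) and Bessel's inequality, $|u_*-u_0|\le2\Lambda/\sqrt D$. The eigenvalue bound and the acceptance test give $|\hat u-u_0|\le2\Lambda/\sqrt D$. Since $|W|\le C\Lambda^2\sqrt d$ and $D\ge d\Lambda^8$, (10) yields
$$|\langle\hat u,W\rangle|\le\Lambda^2|\hat u|+0.05.$$
Every point retained by (8) therefore satisfies
$$\langle\hat u,\Sigma^{-1/2}(v'-g)\rangle\ge\Lambda^{-3}\big(0.1+\langle\hat u,W\rangle\big)>-|\hat u|/\Lambda.$$
So the cut removes at least a fraction $1/e-1/\Lambda\ge1/4$ of $\mathcal K$. This proves Proposition 7 and completes the proof of Theorem 1. ∎
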